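\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\p}{\mathbf P}
\newcommand{\h}{\mathbf H}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CW}{\mathcal W}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title{$\SLE(4)$ for convex gradient interfaces without uniform convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

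\begin{abstract}
We show that the chordal zero-height contour of the planar $\nabla\phi$ model converges to $\SLE(4)$ for every non-constant even convex potential $V\colon\R\to\R$ of at most exponential growth. We assume no smoothness, no strict convexity and no bound on $V''$. The result therefore covers $V(x)=|x|^p$ for all $p\ge1$, and with it the real-valued solid-on-solid model. The required boundary height is $\lambda=\sqrt{\pi/(8\bar a)}$, where $\bar a$ is the effective stiffness. The contour converges jointly with the field to the level line of the limiting Gaussian free field.
\end{abstract}
\maketitle

\section{Introduction}

A planar random surface with a gradient interaction is expected to look like the Gaussian free field (GFF) at large scales, whatever the interaction may be. Contour lines test this principle more severely than averages of the height do. A contour is determined by the signs of individual heights, and these are not continuous functions of the limiting field.

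For the quadratic interaction, Schramm and Sheffield \cite{SS09} proved that contours converge to variants of Schramm's $\SLE(4)$ \cite{S00}. Sheffield conjectured that the same holds for every convex nearest-neighbor potential in a rough phase \cite[Problem 10.1.3]{Sh05}. Miller \cite{M10} treated the chordal contour for even potentials with $0<a\le V''\le A<\infty$ and $V''$ Lipschitz. This article removes those hypotheses on $V''$.

\subsection{Main Results}

Let $V\colon\R\to\R$ be even, convex and non-constant, with $V(0)=0$ and
\begin{equation}\label{growth}
 \log V(Cx)=o(V(x))\quad\text{as }x\to\infty,\text{ for every }C>0 .
\end{equation}
This holds whenever $V(x)\le Ce^{C|x|}$, since either $V$ is Lipschitz or $V(x)/x\to\infty$.

Let $D\subseteq\mathbf C$ be a bounded simply connected domain with smooth boundary, and let $x,y\in\partial D$ be distinct. Triangulate $\frac1n\Z^2$ by adding the diagonals of slope $-1$; they carry no interaction. Let $D_n$ be bounded by a simple cycle of the triangulation which converges uniformly to $\partial D$. Let $x_n\to x$ and $y_n\to y$ be midpoints of boundary edges. The field $h^n$ equals $\lambda$ on the counterclockwise arc from $x_n$ to $y_n$ and $-\lambda$ on the other arc. Inside $D_n$ it has density proportional to $e^{-\CH}$, where
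\[ \CH(h)=\sum_{e}V(\nabla h(e)) \]
and the sum is over the edges of $\frac1n\Z^2$. Extend $h^n$ affinely to the triangles, and let $\gamma^n$ be its zero contour from $x_n$ to $y_n$. This corresponds to the turning rule of \cite{M10}.

\begin{theorem}\label{main}
There exists $\bar a=\bar a(V)\in(0,\infty)$, given by \eqref{cell}, such that the following is true for $\lambda=\sqrt{\pi/(8\bar a)}$. The pair $(h^n,\gamma^n)$ converges in law to $(h,\eta)$. Here $h$ is the GFF on $D$ with covariance $\bar a^{-1}(-\Delta)^{-1}$ and boundary values $\pm\lambda$, and $\eta$ is its zero level line from $x$ to $y$. The fields converge as distributions, and the curves converge uniformly up to reparameterization. In particular, $\gamma^n$ converges to $\SLE(4)$ from $x$ to $y$ in $D$.
\end{theorem}

Examples include $|x|$, $x^4$, $\cosh x$, all even convex polynomials, and potentials with corners or flat pieces. Theorem \ref{main} contains the main theorem of \cite{M10} and identifies its constant $\lambda$. The proof does not use the results of \cite{M10,M11}.

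The only other $\SLE(4)$ limit for a real-valued convex potential that we know of is in the recent preprint \cite{O26}. It treats uniform Lipschitz functions on the triangular lattice and obtains the analogous formula for $\lambda$. Convergence of the field alone is due to \cite{NS97,GOS01,M11} for uniformly convex potentials. In infinite volume it has also been proved for a continuous solid-on-solid model \cite{AW23} and for a class of non-convex potentials \cite{BCS26}. We prove the version that we need in Section \ref{sec:field}.

Theorem \ref{main} is not the whole of Sheffield's conjecture. We do not treat potentials that take the value $+\infty$ or violate \eqref{growth}, anisotropic or tilted models, integer heights, or closed contours.

\subsection{Overview of Level Lines}

Here, and from Section \ref{sec:barriers} on, heights are rescaled so that $\bar a=1$ and $\lambda=\sqrt{\pi/8}$. We use the following results.

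\begin{enumerate}[(L1)]
\item \cite{SS13} A random closed set $A$ is \emph{local} if, given $A$ and a harmonic function $h_A$ on its complement, $h-h_A$ is a zero-boundary GFF off $A$. Unions of local sets determined by $h$ are local. Near a connected piece of one of the sets that is away from the others, the boundary values of the harmonic function are unchanged.
\item \cite{SS13,D09,WW17} Let $h$ have piecewise constant boundary values which exceed $u-\lambda$ on the right of two marked points $p,q$ and are less than $u+\lambda$ on the left. There is a unique simple curve from $p$ to $q$, the \emph{level line of height $u$}, whose initial segments are local sets with boundary values $u+\lambda$ on the right and $u-\lambda$ on the left.
\begin{itemize}
\item If the boundary values are $u-\lambda(1+\rho_L)$ and $u+\lambda(1+\rho_R)$, it is an $\SLE(4;\rho_L;\rho_R)$.
\item Its reversal is the level line of $-h$ of height $-u$.
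\item Until it leaves an open set it is a function of the field in that set. This function is the same for any two GFFs whose laws there are equivalent.
\end{itemize}
\item \cite{ASW19} Let $h$ have constant boundary value $c$, and let $a,b>0$ with $a+b\ge2\lambda$. There is a local set determined by $h$ whose complementary components are simply connected and have boundary value $c-a$ or $c+b$. At a given point, this value minus $c$ and the decrease in log-conformal radius are distributed, up to normalization, as the exit point and exit time of Brownian motion from $(-a,b)$.
\end{enumerate}
We also use the standard fact that $\SLE(4)$ follows any given simple curve, to any given precision, with positive probability.

\subsection{Strategy of Proof}

The proofs in \cite{SS09,M10} obtain the height gap from the law of the interface as seen from a random walk. We do not construct this law. Instead we first pass to a subsequential limit, recording the levels at which curves of the discrete field exist, and compare these curves with the level lines of $h$. There are three main steps.
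\begin{enumerate}
\item For some finite $v$, no discrete curve below level $u-v$ crosses a level line of height $u$.
\item The symmetry $h\mapsto-h$ forces positive discrete curves to cross level lines of positive height. We call such crossings \emph{anchors}.
\item If (1) holds with $v>0$, then anchors increase a boundary one-arm exponent by a definite amount. As a result (1) holds with a smaller $v$.
\end{enumerate}
Hence (1) holds with $v=0$, and this determines the contour.

Several of the tools are borrowed.
\begin{itemize}
\item Step (3) is in the spirit of the enhancement argument of Aizenman and Grimmett \cite{AG91}. The counting of good scales follows \cite{MQ20}.
\item Integrating out a sublattice goes back to \cite{BLL75}; see also \cite{CD12}.
\item The dynamic coupling is due to Funaki and Spohn \cite{FS97}, and the variational approach to the variance to \cite{HS94,NS97}.
\item Cluster reflections for random surfaces come from \cite{Sh05,CAP20}.
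\item Filling in sparse bad regions is standard in degenerate homogenization, and is also used in \cite{O26}.
\end{itemize}

\subsection{Outline}
Section \ref{sec:setup} fixes notation and bounds gradients. Section \ref{sec:moments} contains the coupling and the moment estimates, and Section \ref{sec:field} identifies the limiting field. Section \ref{sec:barriers} rules out long thin trenches and sets up the limit of the discrete curves. Anchors are constructed in Section \ref{sec:anchors}. Steps (1) and (3) are carried out in Section \ref{sec:gap}. Section \ref{sec:end} completes the proof.

\section{Setup and Notation}\label{sec:setup}

In Sections \ref{sec:setup}--\ref{sec:field}, $\Lambda$ is a set of \emph{free} sites of $\frac1n\Z^2$ in a fixed bounded region. The other sites are \emph{pinned}, and we assume that they are connected in the triangulation. They carry data $\psi$ with $|\psi|\le M$, and $h=h^\psi$ is the corresponding field. Constants and $o(1)$ terms are uniform in $\Lambda$ and $\psi$. Differences $\nabla h(e)$ are not rescaled, and $V'$ is the right derivative.

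\begin{lemma}\label{tails}
The law of $h^\psi$ is stochastically increasing in $\psi$, and there is a coupling with $|h^\psi-h^0|\le M$. For every set $S$ of edges meeting $\Lambda$ and every $t>2M$,
\[ \p\big[|\nabla h(e)|>t\text{ for all }e\in S\big]\le\big(2e^{-V(t-2M)/2}\big)^{|S|}. \]
\end{lemma}
\begin{proof}
By convexity, the conditional law of one height is increasing in its neighbors. Running heat-bath dynamics with common quantiles gives monotonicity. It also gives the coupling, since $h^{\pm M}=h^0\pm M$.

For $h^0$, the vector $\zeta=(\nabla h(e))_{e\in S}$ has density proportional to $e^{-\sum V(\zeta_e)}g(\zeta)$ on a space of dimension at most $|S|$. By Pr\'ekopa's theorem $g$ is even and log-concave, so $g(\zeta)\le g(\zeta/2)$. Also $V(t/2)\le V(t)/2$. The substitution $\zeta\mapsto\zeta/2$ now gives $\E\exp(\frac12\sum_S V(\zeta_e))\le2^{|S|}$.
\end{proof}

A local function of the gradients is \emph{tame} if it is bounded by $C+V(C+Cm)^C$, where $m$ is the largest gradient in a bounded window. By \eqref{growth} and Lemma \ref{tails}, tame functions have bounded moments of all orders.

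\subsection{Decimation}
The odd sites form a rotated square lattice whose \emph{faces} are centered at the even sites. Integrating out a free even site gives its face the potential
\[ \CW(h_1,\dots,h_4)=-\log\int\exp\Big(-\sum_iV(t-h_i)\Big)dt . \]
For $i\ne j$ we have $\partial_i\partial_j\CW=-c_{ij}$, where $c_{ij}=\cov(V'(t-h_i),V'(t-h_j))$. Since $\CW$ is invariant under adding constants, it is $C^2$, with Hessian form $\sum_{i<j}c_{ij}(\xi_i-\xi_j)^2$.

The $c_{ij}$ are continuous. They are strictly positive, being covariances of non-constant increasing functions under a law of full support. They are tame, because the distance from $t$ to $[\min h_i,\max h_i]$ is dominated by a variable with density proportional to $e^{-4V}$.

The odd heights thus have density proportional to $e^{-\wh\CH}$. Here $\wh\CH$ is the sum of $\CW$ over faces with free center, plus \emph{boundary terms} $V(h(x)-\psi(y))$ for free odd $x$ adjacent to pinned even $y$. We write $h(f)=2n^{-2}\sum_{x\text{ odd}}f(x)h(x)$.

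\subsection{Good Faces}
Fix a large $K$. A face with free center is \emph{calm} if its corner heights differ by at most $2K$. A face with pinned center is calm if its free corners are within $K$ of the value at the center. A face is \emph{good} if it and its eight neighbors are calm, and \emph{bad} otherwise. A \emph{cluster} is a connected component of the union of the closed bad faces, with its holes filled in.

Let $\xi$ be a function on odd sites which vanishes at pinned sites. Let $\osc_F\xi$ be its oscillation over the corners of $F$, with the value $0$ included if the center of $F$ is pinned. Let $\mathsf N$ be the set of odd sites that are pinned or adjacent to a pinned even site; it is connected. Define $\wt\xi$ as follows.
\begin{itemize}
\item On $\mathsf N$, and on clusters that meet $\mathsf N$, it is zero.
\item On any other cluster it is the value of $\xi$ at the lexicographically first site of the cluster.
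\item Elsewhere it is $\xi$.
\end{itemize}
The outer boundary of a cluster consists of edges of good faces. If the cluster meets $\mathsf N$, then this boundary contains a pinned site or a corner of a good face with pinned center, because the pinned set is connected. Therefore
\begin{align}
 |\nabla\wt\xi(e)|&\le C\sum_{F\text{ good},\ \dist(F,e)\le\rho(e)}\osc_F\xi,\label{fill1}\\
 |\xi(x)-\wt\xi(x)|&\le\sum_{\dist(e,x)\le\rho(x)}|\nabla\xi(e)|+\sum_{F\text{ good},\ \dist(F,x)\le\rho(x)}\osc_F\xi .\label{fill2}
\end{align}
Here $\rho$ is a constant plus the diameter, in lattice units, of the adjacent clusters.

By Lemma \ref{tails} and Peierls' argument, $\rho$ has exponential tails. More precisely, the probability that a region with $m$ sites meets $j$ disjoint connected bad sets of size $k$ is at most $(Cme^{-ck}/j)^j$. A similar bound holds for edges with large gradient. Summing over $k$ gives the following for every $p$, every tame function and every fixed square.
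\begin{equation}\label{avg}
\parbox{0.85\textwidth}{With probability $1-O(n^{-p})$, we have $\rho\le C\log n$ in the square, and the averages over the square of $\rho^p$ and of the tame function are bounded by a constant which does not depend on the square.}
\end{equation}

\section{Dynamic Coupling and Moment Estimates}\label{sec:moments}

This section collects estimates which replace uniform ellipticity. Throughout, fields are restricted to the odd sites.

\subsection{Dynamic Coupling}
Let $h,h'$ have the same free sites and data $\psi,\psi'$, and put $d=h-h'$. Let $\bar c_{ij}$ be the average of $c_{ij}$ over the segment from $h'$ to $h$.

\begin{lemma}\label{cacc}
There is a coupling such that, summing over faces with free center and pairs of their corners,
\[ \E\sum\bar c_{ij}(\chi_iw_i-\chi_jw_j)^2\le\E\sum\bar c_{ij}w_iw_j(\chi_i-\chi_j)^2 \]
for every deterministic $\chi$ in each of the following cases.
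\begin{enumerate}[(i)]
\item No pinned site is within two steps of the support of $\chi$, and $w=d-\mathrm{const}$.
\item At all pinned sites within two steps of the support that are adjacent to free sites we have $\psi\le\psi'$. Also $w=(d-K')^+$ at free sites for some $K'\ge0$, and $w=0$ at pinned sites.
\end{enumerate}
\end{lemma}
\begin{proof}
Run the Langevin dynamics of both fields from equilibrium with the same Brownian motions. Then $\frac12\sum\chi^2w^2$ has time derivative $-\sum_x\chi^2w\,(\partial_x\wh\CH(h)-\partial_x\wh\CH(h'))$. Since $V'$ is monotone, the boundary terms contribute a non-positive amount. A pair of corners contributes
\[ -\bar c_{ij}(d_i-d_j)(\chi_i^2w_i-\chi_j^2w_j)\le-\bar c_{ij}\big[(\chi_iw_i-\chi_jw_j)^2-w_iw_j(\chi_i-\chi_j)^2\big]. \]
Take a limit of time averages of the joint law.
\end{proof}

\begin{lemma}\label{lln}
There is a stationary ergodic law $\mu$ on gradient fields, invariant under lattice symmetries and change of sign, with the following property. For every continuous tame $T$, the average of $T$ over a square at positive distance from the pinned sites converges to $\mu(T)$ in $L^1$.
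\end{lemma}
\begin{proof}
We use \cite[Theorem 1.1]{MP22}: if $X$ has log-concave density $e^{-f}$, then $\var\langle v,X\rangle$ is at most a universal constant times the median of $\langle v,(\operatorname{Hess}f)(X)^{-1}v\rangle$.

Let $Q$ be a box of side $L$ in the odd lattice, far from the pinned sites, and fix $x_0\in\partial Q$. For $x\in Q$, with probability at least $\frac12$ there is a path of length at most $CL$ from $x$ to $x_0$ along good faces. Hence $\var(h(x)-h(x_0))\le CL$. The mean of $h(x)-h(x_0)$ is at most $2M$ in absolute value. By log-concavity, all $L^p$ norms of this difference are $O(\sqrt L)$. The same holds for the field $h'$ in $Q$ with zero data.

Condition on $h$ outside the interior of $Q$. Apply Lemma \ref{cacc}(i) to $w=h-h(x_0)-h'$, with $\chi=1$ except within $\epsilon L$ of $\partial Q$. The right side is $O(L/\epsilon^2)=o(L^2)$. Since the $\bar c_{ij}$ are bounded below when the gradients are bounded, $\nabla w\to0$ in probability at a typical edge as $L\to\infty$. So the averages of $T$ over $Q$ for $h$ and $h'$ differ by $o_L(1)$ in $L^1$.

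Do this in each box of a tiling, independently given the heights on the grid. The fields $h'$ are then i.i.d. It follows that their mean averages converge as $L\to\infty$, which defines $\mu$. It also follows that averages over large boxes concentrate, which gives both the convergence and ergodicity.
\end{proof}

In particular $h(f)$ and $\int hf$ differ by $o(1)$, because the even heights are independent given the odd ones.

\subsection{Variance and Mean}
For the rest of this section and in the next we perturb $\wh\CH$ slightly. We mollify the boundary terms, and we add $\theta_nn^{-2}\sum(\nabla h)^2$, summed over edges of the odd lattice, where $\theta_n\to0$ slowly. The new law has density at most $1+o(1)$ with respect to the old one. So all previous bounds persist. Linear statistics are log-concave, so the conclusions about their means and variances transfer back to the original model.

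For a smooth vector field $\xi=(\xi(x;h))_x$ which vanishes at pinned sites, put
\[ \CE(\xi)=\E\Big[\wh\CH''(\xi,\xi)+\sum_{x,y}(\partial_y\xi(x))^2\Big]. \]
We have the Helffer--Sj\"ostrand bound
\begin{equation}\label{hs}
 \var h(f)\le\sup_\xi\big(2\,\E\,\xi(f)-\CE(\xi)\big).
\end{equation}
Indeed, let $\mathcal L$ be the Langevin generator. The functions $\mathcal L\varphi$ with $\varphi\in C_c^\infty$ are dense among centered functions in $L^2$, and $\E(\mathcal L\varphi)^2=\CE(\nabla\varphi)$.

Let $G_\Lambda(f)=\sup\{\zeta(f)^2:\ \sum(\nabla\zeta)^2\le1,\ \zeta=0\text{ on }\mathsf N\}$ be the discrete Green energy.

\begin{lemma}\label{variance}
We have $\sum(\nabla\E\wt\xi)^2\le C\CE(\xi)$ and $n^{-2}\E\sum|\xi-\wt\xi|\le o(1)\CE(\xi)^{1/2}$. Consequently
\[ \var h(f)\le CG_\Lambda(f)+o(1)\|f\|_\infty^2 . \]
\end{lemma}
\begin{proof}
We first show that, for each value of $K$,
\begin{equation}\label{goodenergy}
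 \E\sum_{F\text{ good}}(\osc_F\xi)^2\le C_K\CE(\xi).
\end{equation}
For faces with free center this follows from positivity of the $c_{ij}$.

Let $x$ be a free corner of a face with pinned center $y$, and condition on all heights but $h(x)$. Take a fixed interval $J$ around $\psi(y)$ which contains $[\psi(y)-K,\psi(y)+K]$ and on which $V'(\cdot-\psi(y))$ is not constant. If the face can be good, then the conditional density of $h(x)$ is bounded above and below on $J$. Now use $\sup_J\xi(x)^2\le C\int_J\big(V''\xi(x)^2+(\partial_x\xi(x))^2\big)$. This proves \eqref{goodenergy}.

The first claim follows from \eqref{fill1}, \eqref{goodenergy}, the Cauchy--Schwarz inequality and the exponential tails of $\rho$.

For the second claim use \eqref{fill2}, and split the edges according to whether they border a face that is good for a larger threshold $K'$. Use \eqref{goodenergy} for those that do, and the added quadratic term for the rest. This gives the bound
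\[ C\big(C_{K'}/n+\theta_n^{-1/2}p(K')\big)\CE(\xi)^{1/2}, \]
where $p(K')\to0$ as $K'\to\infty$. Let $K'\to\infty$ slowly and take $\theta_n=p(K')$. The variance bound now follows from \eqref{hs}.
\end{proof}

\begin{lemma}\label{mean}
If $\psi$ is the restriction of a smooth function $\Psi$, then $|\E h(f)-\Psi(f)|\le C_\Psi G_\Lambda(f)^{1/2}+o(1)$.
\end{lemma}
\begin{proof}
Let $\E_t$ refer to the data $t\Psi$, and let $\partial_\Psi$ be the derivative along $\Psi$ in all heights, free or pinned. Then
\begin{equation}\label{response}
 \tfrac{d}{dt}\E_th(f)=\Psi(f)-\cov_t(h(f),\partial_\Psi\wh\CH).
\end{equation}
By Pr\'ekopa's theorem, $\var_t(\partial_\Psi\wh\CH)\le\E_t\wh\CH''(\Psi,\Psi)$. The right side is at most $C_\Psi$; for the boundary terms, integrate by parts to write $\E V''$ as the mean of a tame function. Since $\E_0h=0$, the claim follows from Lemma \ref{variance}.
\end{proof}

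\section{The Limiting Field}\label{sec:field}

We show that the field converges, and that it keeps its Markov property under conditioning on microscopic information. The method is to prove that the Cram\'er--Rao inequality is asymptotically an equality.

In lattice units, let $Q_L$ be a box of side $L$ in the odd lattice. Define $\bar a_L$ and $\bar a$ by
\begin{equation}\label{cell}
 \bar a_L|p|^2=\inf_\chi\frac1{\operatorname{area}(Q_L)}\,\mu\Big[\sum_{F\subseteq Q_L}\CW''(p\cdot x+\chi)+\sum_{x,y\in Q_L^\circ}(\partial_y\chi(x))^2\Big],\qquad \bar a=\inf_L\bar a_L .
\end{equation}
Here $\CW''(\cdot)$ is the Hessian form. The infimum is over $\chi$ which vanish off the interior $Q_L^\circ$ and are smooth compactly supported functions of the gradients in $Q_L$. It is a quadratic form in $p$, and it is isotropic by symmetry. For $V(x)=x^2/2$ one finds $\bar a=1$.

From now on $\Lambda$ is the set of interior sites of $D_n$.

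\begin{lemma}\label{liminf}
If $\CE(\xi_n)\le C$ and $\E\wt\xi_n\to\bar\xi$ weakly in $H^1$, then $\liminf\CE(\xi_n)\ge\bar a\int_D|\nabla\bar\xi|^2$.
\end{lemma}
\begin{proof}
Let $S$ be a square in $D$ and let $p$ be the average of $\nabla\bar\xi$ over $S$. It suffices to show that the limiting energy per unit area in $S$, which we call $\mathsf e$, is at least $\bar a|p|^2$.

View the triple $(\nabla h,\ n\nabla\xi_n,\ n\partial_y\xi_n(x))$ from a uniform odd site of $S$. By \eqref{goodenergy} it is tight. Let $(\zeta,\Phi,\Theta)$ be a subsequential limit. It is stationary, and $\zeta\sim\mu$. Replace $\Phi$ and $\Theta$ by their conditional expectations given $\zeta$. By the inequalities of Fatou and Jensen, their energy per unit area is at most $\mathsf e$.

We have $\Phi=\nabla u$ for some function $u$. Testing against smooth local functions shows that $\partial_y(u(x)-u(x'))=\Theta(x,y)-\Theta(x',y)$ in the weak sense. By \eqref{fill1}, $n\nabla\wt\xi_n$ is bounded in $L^{3/2}$ on average. So $\nabla\wt u$ is integrable with mean $p$. By the ergodic theorem, $\wt u-p\cdot x$ is within $o(L)$ of a constant in mean over a box of side $10L$.

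Put $w=u-p\cdot x$. Let $Q'$ be a translate of $Q_L$ at distance $2L$ from it. Let $m$ be the average of $w$ over the sites of $Q'$ that lie in no cluster, with clusters computed from the faces within distance $L$ of $Q'$. With probability tending to one, at least half of the sites of $Q'$ qualify; otherwise we take $\chi=0$ below. Then $w-m=o(L)$ at all but $o(L^2)$ sites of $Q_L$, in probability.

The set of qualifying sites does not depend on the heights in $Q_L$. So for $x,y\in Q_L$, the derivative $\partial_y(w(x)-m)$ is $\Theta(x,y)$ minus an average of terms $\Theta(x',y)$. By Jensen's inequality, the squared $L^2$ norm of this average, summed over $y\in Q_L$, is at most $2\sum_{|z|\ge L}\E\,\Theta(0,z)^2=o(1)$.

Let $\chi=\kappa\,T(w-m)$. Here $T$ is a smooth truncation at height $\epsilon L$, and $\kappa$ is a cutoff equal to $1$ except within $\sqrt\epsilon L$ of $\partial Q_L$. Then $p+\nabla\chi=\Phi$ except on a fraction $O(\sqrt\epsilon)+o(1)$ of the edges. On those edges it is $O(1+|p|+|\Phi|)$. By stationarity, the energy of $\chi$ per unit area is at most $\mathsf e+o(1)$ as $L\to\infty$ and then $\epsilon\to0$.

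Finally, take the conditional expectation of $\chi$ given the gradients in $Q_L$. By the Gibbs property this commutes with $\partial_y$ for interior $y$, so it does not increase the energy. Cutting off large gradients and mollifying makes $\chi$ a competitor in \eqref{cell}.
\end{proof}

\begin{proposition}\label{gff}
We have $0<\bar a<\infty$. For any $\lambda$, the field $h^n$ converges in law to the GFF with covariance $\bar a^{-1}(-\Delta)^{-1}$ and boundary values $\pm\lambda$. If $U$ is open with $\overline U\subseteq D$, the zero-boundary part of the limit in $U$ is asymptotically independent of the heights outside $U$.
\end{proposition}
\begin{proof}
Let $g\in C_c^\infty(D)$. Tile the plane by copies of $Q_L$. In each box add to $g$ the function $n^{-1}\chi$, where $\chi$ is a near-minimizer in \eqref{cell} for the local value $p$ of $\nabla g$, chosen linearly in $p$. Call the result $\xi$, and put
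\[ X=\sum_x\big(\xi(x)\partial_x\wh\CH-\partial_x\xi(x)\big). \]
Integration by parts gives $\E[XF]=\E\sum\xi(x)\partial_xF$ for smooth $F$. It also gives
\[ \E X^2=\E\Big[\wh\CH''(\xi,\xi)+\sum_{x,y}\partial_y\xi(x)\,\partial_x\xi(y)\Big]. \]
Only pairs $x,y$ interior to the same box contribute to the last sum. By Lemma \ref{lln}, we can therefore let $L$ and $\chi$ vary slowly with $n$ so that $\xi\to g$ uniformly and $\limsup\E X^2\le\bar a\int|\nabla g|^2$.

Since $\cov(X,h(f))\to\int fg$ and the variance of $h(f)$ is bounded, $\bar a>0$. By \eqref{hs} and Lemmas \ref{variance} and \ref{liminf},
\begin{equation}\label{sharp}
 \limsup\var h(f)\le\bar a^{-1}\textstyle\int f(-\Delta)^{-1}f .
\end{equation}
For $f=-\bar a\Delta g$ the right side is $\bar a\int|\nabla g|^2=\int fg$. Expanding the square shows that
\begin{equation}\label{score}
 X-\big(h(f)-\E h(f)\big)\to0\quad\text{in }L^2 .
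\end{equation}

Let $F$ be a smooth bounded function of finitely many $h(f_i)$. Let $Y$ be a bounded function of the heights outside $U$, and let $g$ be supported in $U$. By \eqref{score},
\[ \cov(YF,h(f))-\E\Big[Y\sum_i\partial_iF\textstyle\int f_ig\Big]\to0 . \]
This is the Gaussian integration by parts formula. It identifies the zero-boundary part in $U$ and gives its independence. Together with \eqref{sharp}, it identifies the centered limit.

It remains to find the mean. Take data $t\Psi$ with $\Psi$ smooth. By \eqref{score}, the covariance in \eqref{response} is $\E\wh\CH''(\xi,\Psi)+o(1)$. Polarizing \eqref{cell} shows that this tends to $\bar a\int\nabla g\cdot\nabla\Psi=\int\Psi f$. So the limiting mean is harmonic. By Lemma \ref{mean} it differs from $\Psi$ by an element of $H^1_0(D)$. For the data $\pm\lambda$, approximate from above and below by smooth data and use monotonicity.
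\end{proof}

\section{Barriers}\label{sec:barriers}

We return to the unperturbed field $h^n$ of Theorem \ref{main}. Convergence of the field says nothing about deep and thin trenches. Our first task is to exclude them. We then describe the joint limit of the field and its curves.

Write $\|g\|_U$ for the $H^{-2}(U)$ norm, after rescaling $U$ to unit size. By Lemma \ref{variance} and log-concavity, $\|h^n\|_U$ has bounded moments and converges along with the field.

\subsection{Absence of Trenches}

\begin{lemma}\label{trench}
Let $B$ be a ball of radius $r$ with $2B\subseteq D$. Let $E_n$ be the event that $B$ contains a curve of diameter at least $\epsilon r$ on which $h^n\le a-M$. There is $C=C(\epsilon,V)$ such that, for $M\ge C$ and any events $G_n$ determined by the heights outside $2B$,
\[ \p[E_n\cap G_n]\le CM^{-2}\,\E\big[\|h^n-a\|_{2B}^2;G_n\big]+o(1). \]
The same holds for curves with $h^n\ge a+M$. Moreover, the probability that $D_n$ contains a curve of diameter $\epsilon$ on which $|h^n|\ge M$ tends to zero as $n\to\infty$ and then $M\to\infty$.
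\end{lemma}
\begin{proof}
Take $a=0$ and $r=1$. The curve yields a lattice path with $h\le-M$ which crosses one of boundedly many small rectangles, say from left to right. Let $\Gamma$ be the highest such crossing. Extend the rectangle downwards, and let $\Lambda$ be the set of its sites below $\Gamma$. Condition on $\Gamma$ and on the heights off $\Lambda$, and let $Y^2$ be the conditional mean of $\|h\|_{2B}^2$. It suffices to show that $Y\ge cM$, except with probability $o(1)$.

Let $h'$ be the field in $\Lambda$ with constant data $-M$, coupled with $h$ by Lemma \ref{cacc}. Put $d=h-h'$, $u=(d-2K)^+$ and $A=1+M+Y$. Call a face good if it is good for both fields. Lemma \ref{tails} applies to $h$ before conditioning and to $h'$ after conditioning. Hence \eqref{avg} holds conditionally, except with probability $o(1)$, and its constants do not depend on $M$.

The function $u$ vanishes at the corners of good faces whose center is on $\Gamma$. Consider rectangles $S\subseteq S'$ whose boundaries are at distance $s\ge n^{-1/2}$, and which avoid the vertical sides and the bottom of the extended rectangle. Lemma \ref{cacc}, \eqref{fill1}, \eqref{avg} and H\"older's inequality give
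\begin{equation}\label{rev}
 \E\|\nabla\wt w\|^2_{L^{3/2}(S)}\le Cs^{-2}\big(1+\E\|\wt w\|^2_{L^4(S')}\big).
\end{equation}
This holds for $w=u$, and also for $w=d$ if $S'$ lies below $\Gamma$. The gradient in \eqref{rev} is that of the interpolated function. We used that $w-\wt w$ is bounded in $L^4$, by \eqref{fill2}, and that the exceptional event in \eqref{avg} is negligible because all moments are polynomial in $n$.

\emph{Step 1: the interior.} Below $\Gamma$ we have the interpolation inequality
\[ \|\wt d\|_{L^4}\le\tau\|\nabla\wt d\|_{L^{3/2}}+C\tau^{-C}\|\wt d\|_{H^{-2}} . \]
Lemma \ref{variance}, applied to $h'$, bounds the last norm by $CA$ in mean square. Let $\varphi(S)$ be the left side of \eqref{rev}. For any $\theta>0$ we obtain
\[ \varphi(S)\le\theta\varphi(S')+C_\theta s^{-C}A^2 . \]
Iterate this with $s$ halved at each step, down to $s=n^{-c}$. For $\theta$ small the series converges and the polynomial a priori bound disappears. Hence $\E\|d\|^2_{L^4(Q)}\le C\tau^{-C}A^2$ for each square $Q$ of side $\tau\ge n^{-c}$ such that $2Q$ lies below $\Gamma$.

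\emph{Step 2: up to $\Gamma$.} The function $\wt u$ vanishes on a connected set that follows $\Gamma$. On squares of side $\tau$ near $\Gamma$, the Poincar\'e--Sobolev inequality therefore gives $\|\wt u\|_{L^4}\le C\tau^{1/6}\|\nabla\wt u\|_{L^{3/2}}$. On the other squares use Step 1. The same iteration yields $\E\|\nabla\wt u\|_{L^{3/2}(S)}^2\le CA^2$, where $S$ covers the middle third of the rectangle.

\emph{Step 3.} Choose $c/\delta$ disjoint squares of side $\delta$ in $S$, below $\Gamma$ and within $C\delta$ of it. Let $f$ be the average of smooth probability densities on these squares. By the Poincar\'e and H\"older inequalities, $\wt u(f)\le C\delta^{1/3}\|\nabla\wt u\|_{L^{3/2}(S)}$. Since $\E h'=-M$,
\[ M-C_\delta Y\le\E\,d(f)\le C+C\delta^{1/3}(1+M+Y). \]
Fixing $\delta$ small gives $Y\ge cM$ for large $M$.

For the last assertion it remains to consider a curve that runs along $\partial D$. It crosses a rectangle which has the exterior of $D$ on its upper side. For $M>\lambda$ the same proof applies.
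\end{proof}

\subsection{The Limiting Configuration}
Fix a countable subgroup $\mathcal D\subseteq C_c^\infty(D)$ which is dense in $C_c^\infty(U)$ for every open $U$. For $f\in\mathcal D$ record the following data.
\begin{itemize}
\item The number $h^n(f)$.
\item The number $R(f)=\CH(h^n+f)-\CH(h^n)$.
\item For dyadic polygonal sets $S,X,Y$, the largest value of $\min(h^n+f)$ and the smallest value of $\max(h^n+f)$ over curves in $S$ from $X$ to $Y$.
\end{itemize}
Let $\omega$ be a subsequential limit of these data, with values in $[-\infty,\infty]$. We realize the convergence almost surely. The configurations $\omega+f$ and $2a-\omega$ are defined in the obvious way.

We say that $\omega$ has a curve \emph{above} (or \emph{below}) level $a$ if the relevant limit is strictly greater (or less) than $a$. A \emph{quad} $Q$ is a dyadic polygon with two marked opposite sides, and $Q^*$ is the same polygon with the other two sides marked. By planar duality, $Q$ has a crossing at level $\ge a$ if and only if $Q^*$ has none below $a$. A continuum curve \emph{crosses} $Q$ if it has a subarc all of whose small perturbations contain a crossing of $Q$.

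Planar arguments about such curves are carried out for $h^n$. Their conclusions are almost sure statements about $\omega$, so they persist under absolutely continuous changes of law. For example, suppose that a region contains no curve of diameter $\epsilon$ at level $\le a$. Then it contains a \emph{net} above $a$, that is, a connected set above $a$ which meets every curve of diameter $10\epsilon$ well inside the region.

The limit has four properties.
\begin{enumerate}[(C1)]
\item The field $h$ is a GFF. Its zero-boundary part in an open set $U$ is independent of its harmonic part and of all data outside $\overline U$.
\item We have $\E[F(\omega+f)e^{-R(f)}]=\E F(\omega)$, and $R$ is additive over disjoint supports. If $f$ is supported in $U$, the conditional mean of $R(f)$ given the data outside $U$ is at most $C\int|\nabla f|^2$.
\item The bound of Lemma \ref{trench} holds conditionally on the data outside $2B$.
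\item Let $E$ be an event depending on the data in a ball $B$. Let $\mathcal C$ be the event that $3B\setminus B$ contains a circuit around $B$ above $a$ and another below $a$. Given the data outside $3B$, we have $\p[2a-\omega\in E,\ \mathcal C]\le\p[\omega\in E]$.
\end{enumerate}

Properties (C1) and (C3) are Proposition \ref{gff} and Lemma \ref{trench}.

For (C2), the identity is exact for $h^n$, and $R(\pm f)$ have non-negative conditional means. Fix an edge, put $\zeta=\nabla h(e)$ and $s=\nabla f(e)$, and integrate by parts in one endpoint $x$. This shows that $V(\zeta+s)+V(\zeta-s)-2V(\zeta)$ has conditional mean at most $s^2$ times that of the tame function $V'(|\zeta|+1)\,|\partial_x\CH|$. By Lemma \ref{lln}, the conditional mean of $R(f)+R(-f)$ is at most $C\int|\nabla f|^2+o(1)$. This entropy bound makes $e^{-R(f)}$ uniformly integrable, and (C2) follows.

For (C4), condition on $|h^n-a|$. The signs of $h^n-a$ then form an Ising model, which is ferromagnetic because $V$ is even and convex. In its Edwards--Sokal coupling, flipping all clusters that meet $B$ and do not leave $3B$ preserves the conditional law. On $\mathcal C$ no cluster joins $B$ to the outside of $3B$, so this reflects all of $B$.

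\subsection{Charts}
Let $U$ be a fixed half-disk, half-annulus or annulus. A \emph{chart} is a pair $(\CG,\varphi)$ with the following properties.
\begin{itemize}
\item $\varphi\colon U\to D$ is a $\CG$-measurable conformal map.
\item $\CG$ is generated by a local set and by the data in some regions, all disjoint from $\varphi(U)$.
\item Given $\CG$, the centered part of $h\circ\varphi$ has $\E\|\cdot\|_U^2\le C$.
\end{itemize}
In our applications the last condition holds because the straight sides of $U$, or its outer circle, are mapped into the revealed set.

The chart is \emph{$L$-good} if $\E[\|h\circ\varphi\|_U^2\,|\,\CG]\le L$. By Koebe's theorem, (C2)--(C4) apply conditionally on $\CG$ in compact subsets of a good chart, with constants that depend only on $L$ and the subset. Test functions and quads defined in a chart are tacitly approximated by elements of our countable families.

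\begin{lemma}\label{charts}
Let $(\CG_i,\varphi_i)_{i\le N}$ be charts with disjoint images. Suppose that $\CG_i$ is increasing and that the data in $\varphi_i(U)$ are $\CG_{i+1}$-measurable. Let $\Gamma$ be a local set which is determined by $h$ and determines the $\varphi_i$. Let $E$ be a $\Gamma$-measurable event on which the following holds in each chart: $\Gamma$ contains the straight sides of $U$ or a crossing of the annulus, it meets the chart only in level lines, and $|h_\Gamma|\le C$. Then
\[ \p[E,\ \text{at least }j\text{ of the charts are not }L\text{-good}]\le C^Ne^{-cLj}. \]
If $\Gamma$ is $\CG_1$-measurable, this holds conditionally on $\Gamma$.
\end{lemma}
\begin{proof}
Let $Y_i=\|h\circ\varphi_i\|_U$. For $v\in H^1_0(D\setminus\Gamma)$, the Poincar\'e inequality and disjointness give
\[ \sum_i\|v\circ\varphi_i\|^2_{L^2(U)}\le C\int|\nabla v|^2 . \]
So, given $\Gamma$, the Gaussian vector $((h-h_\Gamma)\circ\varphi_i)_i$ has covariance of norm at most $C$ and trace at most $CN$ in $\bigoplus H^{-2}(U)$. Hence $\E[e^{c\sum Y_i^2};E]\le C^N$.

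Let $Y_i'$ be the norm of the centered part of $h\circ\varphi_i$ given $\CG_i$. Successive conditioning gives $\E e^{c\sum Y_i'^2}\le C^N$. Finally, $\E[Y_i^2\,|\,\CG_i]\le(Y_i+Y_i')^2+C$.
\end{proof}

\section{Anchors}\label{sec:anchors}

In this section we show that a level line of positive height cannot be followed by negative discrete curves. If it could, then by sign symmetry a line of the same height could also be followed by strictly positive curves. Small perturbations of the two lines can be made to cross, which is absurd.

An \emph{anchor} on a curve is a quad $Q$ crossed by the curve, together with a crossing of $Q^*$ above level $0$. Let $U$ be the upper unit half-disk.

\begin{proposition}\label{anchor}
For $0<u_0<u_1$ and $L>0$ there exist $c>0$ and a finite family $\mathcal Q$ of quads in $\frac12U$ such that the following is true. Consider an $L$-good chart on $U$ in which $h$ has boundary values $u-\lambda$ on $(-1,0)$ and $u+\lambda$ on $(0,1)$, where $u\in[u_0,u_1]$. With conditional probability at least $c$, the level line of height $u$ from $0$ has an anchor with quad in $\mathcal Q$ before it leaves $\frac12U$.
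\end{proposition}

We first prove the continuum input. Let $g$ be the GFF on $\h$ with boundary values $\pm\lambda$, and write $\eta(\cdot)$ for the zero level line from $0$. Fix a ball $B$ with $\overline{4B}\subseteq\frac12U$. Let $g^\flat$ equal $-g$ on $B$, and extend it independently using the conditional law of the GFF given its restriction to $B$.

\begin{lemma}\label{cross}
For every $\epsilon>0$ there are $f_1,f_2\in C_c^\infty(\frac12B)$ with $|f_i|<\epsilon$, and quads $Q_1,Q_2\subseteq\frac12B$, with the following properties. Every crossing of $Q_1$ meets every crossing of $Q_2$. With positive probability, $\eta(g+f_1)$ crosses $Q_1$ and $\eta(g^\flat+f_2)$ crosses $Q_2$, both before leaving $\frac12U$.
\end{lemma}
\begin{proof}
\emph{Step 1: small shifts make lines cross.} Let $\phi\ne0$ be a bump function in $\h$ with $|\phi|<\epsilon$. Given $\eta(g)$, let $m$ and $\|\phi\|_\nabla^2-\sigma$ be the conditional mean and variance of the centered variable $(g,\phi)_\nabla$. The law of $\eta(g+\phi)$ has density $e^{m-\sigma/2}$ with respect to that of $\eta(g)$. Since $\E m=0<\E\sigma$, the two curves differ with positive probability. Replacing $\phi$ by minus its mirror image if necessary, we may assume that with positive probability $\eta(g+\phi)$ has a point strictly to the right of $\eta(g)$.

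By (L2), applied in both directions, the two curves share an initial and a terminal segment. So with positive probability this point exists and the curves differ only inside a fixed annulus around $0$. Scaling acts ergodically on $g$. Hence, almost surely, this event occurs for $\phi(\cdot/r)$ with arbitrarily small $r$ and with arbitrarily large $r$.

Choose such scales $r_1\ll r_2$, with corresponding curves $\eta_1$ and $\eta_2$. Consider two paths.
\begin{itemize}
\item The first goes from $\R_+$ to the point of $\eta_1$ on the right of $\eta(g)$, and then along $\eta_1$ to $\infty$.
\item The second goes from $0$ along $\eta_2$ to its point on the right of $\eta(g)$, and then to $\R_+$.
\end{itemize}
The connections to $\R_+$ are made on the right of $\eta(g)$, near the scales $r_1$ and $r_2$. The endpoints of the two paths alternate, so they meet, and so do all small perturbations of them. They can only meet on compact subarcs of $\eta_1$ and $\eta_2$. Thin tubes around these subarcs are therefore quads whose crossings all intersect.

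\emph{Step 2: bringing the two lines together.} With positive probability, $\eta(g)$ and $\eta(g^\flat)$ follow prescribed tubes which approach the center of $B$ from opposite sides and are disjoint in $B$. Indeed, given $g^\flat$ near its tube, the law of $g$ near the other tube is equivalent to its original law. Condition on these initial pieces.

Since $g^\flat=-g$ on $B$, the law of $g$ near the gap between the tips is equivalent to that of a GFF $g_0$ in the doubly slit domain with boundary values $\pm\lambda$. Let $f_1,f_2$ be supported off the slits. While it stays near the gap, $\eta(g+f_1)$ continues as the level line of $g_0+f_1$ from the first tip to the second. Likewise $\eta(g^\flat+f_2)$ continues as the reversal of the level line of $g_0-f_2$.

With positive probability the level line of $g_0$ stays near the gap. Apply Step 1 to $g_0$, with $f_1$ close to one tip and $f_2$ close to the other. The curves depend continuously in probability on $f_1,f_2$, and crossing is an open condition. So $f_i$ and $Q_i$ may be taken from countable families, and some fixed choice has positive probability.
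\end{proof}

\begin{proof}[Proof of Proposition \ref{anchor}]
Suppose not. Then there is a sequence of conditional laws, in $L$-good charts, along which the probability of an anchor in each fixed quad tends to zero. We note three facts about this sequence.
\begin{enumerate}[(i)]
\item The law of $h-u$ on $\frac12U$ and that of $g$ are mutually contiguous, by the Cameron--Martin theorem.
\item For fixed $f\in C_c^\infty(\frac12U)$, the laws of $\omega+f$ and $\omega$ are mutually contiguous, by (C2).
\item The law of $2u-\omega$ on $B$ is contiguous to that of $\omega$ on $B$.
\end{enumerate}
To see (iii), let $f$ vanish on $B$ and be very large and positive on one annulus in $3B\setminus B$ and very negative on another. By (C3), $\omega+f$ has the two circuits in (C4) with probability close to one. Now apply (ii) and (C4).

Let $\omega^\flat$ consist of the data of $2u-\omega$ in $\frac12B$, together with the field $h^\flat=u+g^\flat$ built from $g=h-u$ on $B$. By (C1), the data in $\frac12B$ are conditionally independent of the field outside $B$ given the field in $B$. So (i) and (iii) show that the law of $\omega^\flat$ is contiguous to the corresponding marginal of $\omega$.

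Take $f_i,Q_i$ from Lemma \ref{cross} with $\epsilon<u_0$. By (i), the event in that lemma has probability bounded below. By contiguity, with probability tending to one, $\omega+f_1$ has no anchor in $Q_1$ and $\omega^\flat+f_2$ has none in $Q_2$. By duality, $Q_1$ then has a crossing on which the height is at most $\epsilon$, and $Q_2$ has one on which it is at least $2u-\epsilon$. These crossings meet, which is impossible.
\end{proof}

\section{The Height Gap}\label{sec:gap}

A random simply connected domain $O$ is \emph{admissible with boundary value $b$} if it is a complementary component of a local set $A$ determined by $h$, and $h_A\equiv b$ on $O$. We always condition on $A$. A \emph{line} is a level line of height $u$ in such a domain, with $|u-b|<\lambda$. Curves below level $a$ \emph{reach} $\partial O$ if some compact subset of $O$ is joined by such curves to the complement of every compact subset of $O$.

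\begin{proposition}\label{notouch}
If $O$ is admissible with boundary value $b$ and $a<b-\lambda$, then almost surely curves below level $a$ do not reach $\partial O$.
\end{proposition}

Let $\mathsf P(v)$ be the following statement: for every line, of any height $u$, almost surely every quad that it crosses has a crossing at level $\ge u-v$. Thus no curve below $u-v$ can cross the line.

\begin{lemma}\label{start}
$\mathsf P(v)$ holds for some $v<\infty$.
\end{lemma}

\begin{lemma}\label{improve}
For each $v>0$ there is $\delta>0$ such that $\mathsf P(v)$ implies the following. In every admissible domain $O$, with boundary value $b$, curves below level $b-\lambda-v+\delta$ almost surely do not reach $\partial O$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{notouch}]
Consider a line of height $u$. A complementary component on its right is bounded by a part of the line, with boundary value $u+\lambda$, and by an arc of the old boundary. In this component draw the level line of height $u$ between the two junctions, with its right side facing the first line. It does not touch the first line except at its ends. The region between the two is admissible with boundary value $u+\lambda$.

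A curve which crosses the first line reaches the boundary of such a region. So Lemma \ref{improve} shows that $\mathsf P(v)$ implies $\mathsf P(v-\delta)$ whenever $v>0$. The set of $v$ for which $\mathsf P(v)$ holds is closed, and it is non-empty by Lemma \ref{start}. It therefore contains every $v>0$. Apply Lemma \ref{improve} with $v=b-\lambda-a$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{start}]
Let $\gamma$ be a line of height $u$ in $O$, and subtract $u$ from all heights. Fix a small ball $B(z,r)\subseteq O$. Use as charts the annuli $\{2^{-i-1}r<|\cdot-z|<2^{-i}r\}$, $i<N$, where $\CG_i$ contains all data outside the outer circle.

Suppose that $\gamma$ meets $B(z,2^{-N}r)$. For large $L$, Lemma \ref{charts} shows that half of the charts are $L$-good, except with probability $2^{-3N}$. By (C3), for large $v$ a good chart contains a circuit above $-v$ with conditional probability as close to one as we like. So the probability that $\gamma$ meets $B(z,2^{-N}r)$ and there is no such circuit is at most $2\cdot2^{-3N}$.

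Take a union bound over $O(4^N)$ centers. Almost surely, every point of $\gamma$ in $O$ is surrounded by arbitrarily small circuits above $-v$. So no curve below $-v$ crosses $\gamma$.
\end{proof}

We now outline the proof of Lemma \ref{improve}. A curve that reaches $\partial O$ is confined by a line $\eta$ which barely touches $\partial O$. The probability that $\eta$ comes within distance $r$ of a given boundary point is $r^{1-O(\delta)}$. At a positive fraction of the scales, a local shift of the field joins anchors into a fence which stops the curve and leaves $\eta$ unchanged. This gains a factor $r^{c}$ with $c$ independent of $\delta$, and a union bound finishes the proof.

\begin{proof}[Proof of Lemma \ref{improve}]
Add a constant to the heights so that $b=v+\lambda-\delta$; the level in question is then $0$. Put $\theta=\delta/\lambda\le\frac12$. Exponential rates below may depend on $v$, but not on $\theta$ or $O$. We work in conformal coordinates for $O$ and call its boundary the \emph{wall}.

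\smallskip\noindent\emph{Step 1: reduction to an arm event.}
Suppose that the conclusion fails. Then with positive probability, curves below $0$ join a fixed compact set $J$ to points arbitrarily close to a fixed short arc $I$ of the wall.

Let $\eta$ be the line of height $v$ between two points outside $I$, with $I$ on its right. It is an $\SLE(4;\theta-2;-\theta)$. By $\mathsf P(v)$, no curve below $0$ crosses it. Condition on a small initial piece of $\eta$, away from $I\cup J$, for which the event above retains positive probability. Let $w$ be a point close to the left side of the current excursion of $\eta$ from the wall.

Let $\mathcal S$ be the event that, at all later times $t$, the left side of $\eta[0,t]$ has harmonic measure at least $\frac12$ from $w$. Let $\mathcal A$ be the event that there are connected sets below $0$ which contain a circuit around $w$, come arbitrarily close to $I$, and each stay at positive distance from the wall. We claim that $\p[\mathcal S\cap\mathcal A]>0$ if $w$ is close enough to $\eta$.

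Let $X_t=h_{\eta[0,t]}(w)-(v-\lambda)$. It is at least $\lambda$ times the harmonic measure of the complement of the left side. Let $f\ge0$ vanish near the initial piece, and let $F_t\ge0$ be the value at $w$ of its harmonic extension from $\eta[0,t]$. By Girsanov's theorem, $X_t+F_t$ is a martingale under the law of $h-f$. So $\omega-f$ satisfies $\mathcal S$ with probability at least $1-2X_0/\lambda$, whatever $f$ is. This is close to one if $w$ is close to $\eta$.

Now take $f$ very large on a connected region containing $J$ and a loop around $w$. By (C3), $\omega-f$ has a net below $0$ there with probability close to one. The curves which were below $0$ remain so. Hence $\omega-f$ satisfies $\mathcal S\cap\mathcal A$ with positive probability, and by (C2) so does $\omega$. It remains to show that this is impossible.

\smallskip\noindent\emph{Step 2: the cost of an arm.}
Fix $x\in I$ and map $O$ to $\h$ with $x$ sent to $\infty$. Let $W$ be the driving function of $\eta$, and let $X^-\le W\le X^+$ be its force points. Put $Z=W-X^-$ and $\Delta=X^+-X^-$. Then $\Delta$ is comparable to the radius of $\eta[0,t]$, and until $Z$ hits zero
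\[ dZ=2\,dB+\frac{\theta\Delta}{Z(\Delta-Z)}\,dt,\qquad d\Delta=\frac{2\Delta}{Z(\Delta-Z)}\,dt . \]
In the time $s=\log\Delta$, the ratio $y=Z/\Delta$ solves
\[ dy=\sqrt{2y(1-y)}\,dB'+(\theta/2-y)\,ds . \]
Put $\beta=1-\theta/2$. Then $y^\beta e^{\beta^2s}$ is a martingale until $y$ hits zero. Let $\p^*$ be the law weighted by it.

Under $\p^*$, the process $y$ has stationary law $\mathrm{Beta}(2-\theta/2,1-\theta/2)$. By monotonicity in the starting point, $\E^*y_s^{-3/2}$ is bounded in $s$. Let $\ell$ be a constant to be fixed in Step 3, and let $E$ be the event that $y$ stays positive until $s=\ell N$. From now on $\eta$ is stopped at that time. For any event $F$ determined by $\eta$, H\"older's inequality gives
\begin{equation}\label{arm}
 \p[E\cap F]\le Ce^{-\beta^2\ell N}\p^*[F]^{1/3}.
\end{equation}
Here $C$ depends on the initial piece, uniformly in $x\in I$. Under $\p^*$ the drift of $Z$ is at least $(4-\theta)/Z$, so $Z^{-1/2}$ is a supermartingale.

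Let $\mathcal A_x$ be the event that a connected set as in $\mathcal A$ comes within $c'e^{-\ell N}$ of $x$, where $c'$ is small. Then $\mathcal S\cap\mathcal A_x\subseteq E$. Indeed, suppose that $Z$ hits zero. If $w$ is then in the unbounded component, it sees none of the left side of $\eta$, contrary to $\mathcal S$. Otherwise an excursion of $\eta$ separates $w$ from $x$, and the connected set would have to cross it.

\smallskip\noindent\emph{Step 3: clean blocks.}
For $k_0\le k<N$, with $k_0$ large, let $T_k$ be the first time with $s\in[k\ell,k\ell+1]$ and $y=\frac12$. The $k$th \emph{window coordinates} are the Loewner coordinates at time $T_k$, normalized so that $W=0$ and $X^\pm=\pm1$.

Call block $k$ \emph{straight} if $T_k$ exists and $\eta$ then follows the segment $[0,iH]$ to within $\frac1{10}$, in the window coordinates, ending at a time $T_k'$. The constant $H$ is fixed below, and $\ell$ is much larger than $\log H$. The regions $\{\frac32<|z|<7\}$ of different windows are then disjoint.

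Given the past, $T_k$ exists with $\p^*$-probability bounded below. While $\eta$ follows the segment, $W$ is a Brownian motion with bounded drift. So each block is straight with conditional probability at least some $2c_0>0$. In Step 6 we add to the definition a condition which fails with probability at most $c_0$.

Let $\mathcal L_k$ be the part of $\{|z|\le7\}$ to the left of $\eta[T_k,T_k']$. At time $T_k'$ the image of $\mathcal L_k$ lies within $C_1$ of $X^-$, in window units, where $C_1$ does not depend on $H$. By Loewner's equation these distances do not increase as long as $Z>2C_1$. Call a straight block \emph{clean} if $Z$ stays above $2C_1$ after $T_k'$. In that case $\eta$ never enters $\mathcal L_k$ again.

Choose $H$ so that $Z(T_k')\ge32C_1$. Choose $\ell$ so that the thresholds of successive blocks differ by a factor of at least $16$. Keep the straight blocks on a stack: push block $k$ at time $T_k'$, and pop it when $Z$ falls to its threshold. After each push or pop, $Z$ is at least $16$ times the threshold of the top block. So the next event is a pop with conditional probability at most $\frac14$. Hence
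\begin{equation}\label{clean}
 \p^*[\text{fewer than }c_0N/4\text{ blocks are clean}]\le Ce^{-cN}.
\end{equation}

\smallskip\noindent\emph{Step 4: a second line.}
Condition on $\eta$. In a clean block, let $\alpha$ be the line of height $b$ in $O$ started from a rational point of the wall very near $-4$, in the window coordinates. Use the unit half-disk around its starting point as a chart.

If this chart is $L$-good, the law of $\alpha$ is uniformly equivalent near its start to that of $\SLE(4;-1;-1)$. So with probability bounded below, $\alpha$ reaches height $\frac14$ within distance $\frac12$ of its start, and a small half-disk chart at its tip is $L'$-good. Since $b>0$, Proposition \ref{anchor} applies in that chart. We stop $\alpha$ when it leaves half of the chart.

By Lemma \ref{charts}, for $L$ large at least half of the charts of the clean blocks are good, except with probability $e^{-cN}$. So there is $c_1>0$ with the following property. Given any $\eta$ with $c_0N/4$ clean blocks, at least $c_1N$ of them have an anchor on $\alpha$, except with probability $Ce^{-cN}$.

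\smallskip\noindent\emph{Step 5: anchors on $\eta$.}
In each block, for as long as $\eta$ follows the segment, stop it when it first reaches the heights $\frac72+\frac jm$, $0\le j<m$. At each of these times take a half-disk chart at the tip whose image lies within $\frac1{3m}$ of the tip. These charts are disjoint, and we reveal them in order.

By Lemma \ref{charts}, we can fix $L$ so that at most $c_1N/8$ blocks have more than $m/2$ charts that are not $L$-good, except with probability $e^{-mN}$. By Proposition \ref{anchor}, the conditional probability that a block has $m/2$ good charts and no anchor is at most $(1-c)^{m/2}$.

Fix $m$ large. Then, except with $\p$-probability $Ce^{-2\ell N}$, all but $c_1N/4$ of the straight blocks have an anchor on $\eta$.

\smallskip\noindent\emph{Step 6: the shifts.}
In a clean block, consider the points of $\mathcal L_k\cap\{2<|z|<6\}$ at distance at least $\epsilon$ from the boundary of this set and from $\alpha$. Let the \emph{core} be the component of these points that contains $4e^{3\pi i/4}$.

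We require that, for each of the finitely many quads $Q$ in Steps 4 and 5 that is crossed by its curve, every crossing of $Q^*$ has a piece of diameter $10\epsilon$ well inside the core. The curves $\eta$ and $\alpha$ are simple, and their laws in the window are uniformly equivalent to fixed laws. So for small $\epsilon$ this requirement fails with probability as small as we like. We add it to the definitions in Steps 3 and 4. This is harmless, because $c_0$ and $c_1$ can be fixed before $\epsilon$.

Choose $f_k\ge0$ which equals $M+1$ on the core and is supported in $\mathcal L_k\cap\{2<|z|<6\}$, away from $\eta$, $\alpha$ and the wall. We may choose it from a finite family $\mathcal F$ that is fixed in the window coordinates.

Apply Lemma \ref{charts}, (C2) and (C3) in the charts $\{\frac32<|z|<7\}$ at the times $T_k$. For $M$ and $R_0$ large, except with probability $Ce^{-2\ell N}$, all but $c_1N/4$ of the windows have the following two properties.
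\begin{itemize}
\item There is no curve of diameter $\epsilon$ at level $\le-M$ in $\{2\le|z|\le6,\ \operatorname{Im}z\ge\epsilon/2\}$.
\item $R(f)\le R_0$ for all $f\in\mathcal F$.
\end{itemize}
Call a block \emph{ready} if it is clean, has both anchors, and has these two properties. By \eqref{arm}, \eqref{clean} and Steps 4--6,
\begin{equation}\label{ready}
 \p[E,\ \text{fewer than }c_1N/2\text{ blocks are ready}]\le Ce^{-\beta^2\ell N-cN}+Ce^{-2\ell N}.
\end{equation}

\smallskip\noindent\emph{Step 7: fences.}
Call a clean block \emph{closed} if there is a neighborhood of $\overline{\mathcal L_k}$ in which no curve below $0$ crosses $\{2\le|z|\le6\}$ while staying at positive distance from the wall. This depends only on $\eta$ and on the data in $\{\frac32<|z|<7\}$.

On $\mathcal S\cap\mathcal A_x$ no block is closed. To see this, consider the arc of $\eta$ from its last visit to the wall before $T_k$ until it reaches $|z|=7$. If $w$ were on the right of this arc, Brownian motion from $w$ would have to reach $|z|=7$ in order to hit the left side of $\eta[0,T_k']$. For $k\ge k_0$ this contradicts $\mathcal S$. So $w$ is on the left. By $\mathsf P(v)$ the connected set in $\mathcal A_x$ cannot cross the arc. It therefore crosses the half-annulus within any given neighborhood of $\overline{\mathcal L_k}$.

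On the other hand, if block $k$ is ready for $\omega$, then it is closed for $\omega+f_k$. The shift does not change $O$, $\eta$ or $\alpha$, and it preserves the anchors because $f_k\ge0$. It creates a net above $0$ in the core, and this net meets both anchors. By $\mathsf P(v)$, the last excursion of $\alpha$ is followed, to within any distance of the wall, by a curve at level $\ge b-v>0$. That curve meets the anchor on $\alpha$. Together these curves form a fence above $0$, which runs from the wall to a point strictly on the right of $\eta$.

Let $E'\subseteq E$ be the event that no block is closed and at least $c_1N/2$ blocks are ready. For $\omega\in E'$ and any set $S$ of ready blocks, consider $\omega+\sum_{k\in S}f_k$. It belongs to $E$, it has the same $\eta$, and its set of closed blocks is exactly $S$. So it determines $S$, and it has at most $|\mathcal F|^{|S|}$ preimages. By (C2),
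\[ \p[E]\ge\E\Big[\mathbf 1_{E'}\sum_{S}\big(e^{-R_0}/|\mathcal F|\big)^{|S|}\Big]\ge\big(1+e^{-R_0}/|\mathcal F|\big)^{c_1N/2}\,\p[E']. \]
Combining this with \eqref{arm} and \eqref{ready} gives
\[ \p[\mathcal S\cap\mathcal A_x]\le Ce^{-\beta^2\ell N-cN}+Ce^{-2\ell N}, \]
where $c$ and $\ell$ do not depend on $\theta$.

The event $\mathcal A$ implies $\mathcal A_x$ for one of $O(e^{\ell N})$ points $x\in I$. Choose $\theta$ so small that $(1-\beta^2)\ell<c$, and let $N\to\infty$. Then $\p[\mathcal S\cap\mathcal A]=0$, contradicting Step 1.
\end{proof}

\section{Completing the Proof}\label{sec:end}

Let $\eta$ now be the zero level line of $h$ from $x$ to $y$, and let $\Omega_\pm$ be the components of $D\setminus\eta$ with boundary values $\pm\lambda$. Pass to a further subsequence along which $\gamma^n$, and the countably many explored sets used below, converge in the Hausdorff metric.

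\subsection{Locating the Contour}
The domain $\Omega_+$ is admissible. Apply (L3) in it with $a=2\lambda$ and $b=\epsilon$. As $\epsilon\to0$, a given compact subset of $\Omega_+$ lies in a single component with boundary value $\lambda+\epsilon$, with probability tending to one. The contour $\gamma^n$ is at level $0<\epsilon$ and ends on $\partial D_n$. By Proposition \ref{notouch} it eventually avoids that compact set. By symmetry the same holds for $\Omega_-$. So the limit of $\gamma^n$ is contained in $\eta\cup\partial D$.

It remains to show that $\gamma^n$ neither runs along $\partial D$ nor retraces $\eta$. Let $K_n$ be one of the following sets.
\begin{itemize}
\item The pinned sites.
\item The pinned sites, together with the vertices of the triangles that $\gamma^n$ visits before it hits a fixed ball, when explored from $x_n$ or from $y_n$.
\end{itemize}

\begin{lemma}\label{attach}
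Let $B$ be a ball. Almost surely, if $\frac14B$ meets $\partial\Omega_+$ and $\lim K_n$ contains $B\cap\partial\Omega_+$, then the following is true. There are a point $z\in B\cap\Omega_+$ and, for large $n$, curves in $B\cap\{h^n>0\}$ from $K_n$ to within $o(1)$ of $z$.
\end{lemma}
\begin{proof}
Reveal the positive clusters in $B$ that are attached to $K_n$, together with their neighbors. Then reveal all clusters of $\{h^n>M\}$ attached to the revealed set, again with their neighbors. Call the result $K_n'$, and let $K'$ be its limit.

By Lemma \ref{trench}, with probability tending to one as $M\to\infty$, the clusters of the second kind do not enter $\frac12B$. On this event the remaining field has data at most $M$ everywhere and at most $0$ in $\frac12B$. It is thus dominated by the field with data $M\Psi$, where $\Psi\ge0$ is smooth, vanishes on $\frac14B$ and equals $1$ off $\frac12B$.

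Let $f$ be a probability density supported in $\frac14B\setminus K'$. Lemmas \ref{variance} and \ref{mean} give
\[ \p[h(f)>\lambda/2\,|\,K']\le C_MG(f), \]
where $G(f)$ is the Green energy of $f$ in the complement of $K'$.

For a component $Y$ of $\frac14B\setminus K'$, choose densities $f_j$ in $Y$ by a fixed rule, so that their Green energy relative to $\partial Y\cap\frac14B$ is at most $2^{-j}$. This is done by spreading $f_j$ over many small balls near this part of the boundary. By the Borel--Cantelli lemma, $\limsup h(f_j)\le\lambda/2$.

If the conclusion of the lemma fails, then $K'$ does not meet $\Omega_+\cap\frac14B$. So some such $Y$ is also a component of $\Omega_+\cap\frac14B$. Conditioning on $\eta$ instead gives $h(f_j)\to\lambda$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Apply Lemma \ref{attach} to the pinned sites and to small rational balls on the positive arc. It gives positive curves which join every part of this arc to the interior, and $\gamma^n$ cannot cross them. So $\gamma^n$ does not run along the positive arc. By symmetry it does not run along the negative arc. Hence $\gamma^n\to\eta$ in the Hausdorff metric.

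Suppose that the convergence is not uniform up to reparameterization. Then there are $s<t$ such that, along a subsequence, $\gamma^n$ comes within $o(1)$ of $\eta(t)$ and later within $o(1)$ of $\eta(s)$. Explore $\gamma^n$ from $x_n$ until it hits a small rational ball around $\eta(t)$. Explore it also from $y_n$ until it hits a small rational ball around $\eta(s)$. The first piece precedes the second along $\gamma^n$, and the limits of both contain a common subarc of $\eta(s,t)$.

Choose small disjoint balls $B_1,B_2$ on this subarc, with $B_1$ before $B_2$ along $\eta$. By Lemma \ref{attach}, there is a positive curve in $B_1$ attached to the second piece, and one in $B_2$ attached to the first piece. Both reach points of $\Omega_+$. Extend them through $\Omega_+$ to the positive arc by disjoint paths, so that the path from $B_1$ ends nearer to $x$.

For large $n$ these are disjoint arcs on the positive side of $\gamma^n$, joining the positive arc to $\gamma^n$. By planarity, the arc through $B_1$ meets $\gamma^n$ earlier than the arc through $B_2$. But the former lands on the second piece and the latter on the first. This is a contradiction.

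Thus every subsequence has a further subsequence along which $(h^n,\gamma^n)$ converges to $(h,\eta)$. By Proposition \ref{gff} and (L2), $h$ is the GFF of the theorem and $\eta$ is an $\SLE(4)$. Undoing the normalization of the heights gives $\lambda=\sqrt{\pi/(8\bar a)}$. \qed

\end{document}
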